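\documentclass[leqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\nn}[1]{[\![#1]\!]}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\av}{av}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[No strong coupling phase for fractional KPZ]{Absence of a strong coupling phase for the fractional KPZ equation of order below $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
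We prove that the fractional Kardar--Parisi--Zhang equation in $\R^d$ has no strong coupling phase when the order $\alpha$ of the fractional Laplacian is less than $3/2$. The noise is Gaussian, white in time, and smooth with finite range in space. In every dimension and for every noise strength, the solution with flat initial data converges, after centering and rescaling, to the solution of the fractional Edwards--Wilkinson equation with an effective noise coefficient. We also determine the growth of the height variance, and show that height increments converge at a polynomial rate when the initial time is sent to $-\infty$. In dimension one, $3/2$ is the predicted threshold above which KPZ behaviour becomes possible. Neither a Cole--Hopf transform nor an explicit invariant measure is available. The proofs rest on the upper bound $1/2$ for the roughness exponent, which we establish for all $d$ and all $\alpha\in(0,2)$, and on large-scale regularity for the linearized equation.
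\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the large-scale fluctuations of the fractional KPZ equation started from a flat interface:
\begin{align}\tag{fKPZ}\label{eq:kpz}
\left\{
\begin{aligned}
\partial_t h&=\mL h+\tfrac12|\nabla h|^2+\varphi*\dot W,\qquad &(t,x)&\in(0,\infty)\times\R^d,\\
h(0,x)&=0, &x&\in\R^d,
\end{aligned}
\right.
\end{align}
where $\dot W$ is space-time white noise, the convolution acts in space, and
\[
\mL=-(-\Delta)^{\alpha/2}+\nu\Delta,\qquad \alpha\in(0,2),\quad \nu\ge0 .
\]
The function $\varphi\geq0$ is smooth and compactly supported. A positive coefficient in front of the fractional Laplacian and a nonzero coefficient in front of the nonlinearity can be removed by rescaling $t$ and $h$. The coupling constant is therefore the amplitude of $\varphi$, and we put no restriction on it. The question is whether a large coupling constant changes the scaling behaviour, as it is expected to do for the classical KPZ equation. We show that it does not when $\alpha<3/2$.
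\medskip

\noindent\textbf{Main results.} All results hold in every dimension $d\ge1$ and at every noise strength.
\medskip

\noindent\textit{Edwards--Wilkinson limit and growth of the variance (Theorems \ref{thm:EW} and \ref{thm:var}).} Let $\alpha<3/2$. There is a constant $\sigma\in[\int\varphi,\infty)$ such that, as $N\to\infty$, the field
\[
N^{\frac12(\frac d\alpha-1)}\big(h(Nt,N^{1/\alpha}x)-\E h(Nt,0)\big)
\]
converges in law, when tested in space, to the solution of the linear equation $\partial_t\mathfrak h=-(-\Delta)^{\alpha/2}\mathfrak h+\sigma\dot W$ with $\mathfrak h(0)=0$. The variance of $h(t,x)$ is of order $t^{1-1/\alpha}$ if $d=1<\alpha$, of order $\log t$ if $d=\alpha=1$, and bounded if $d>\alpha$. The orders $\alpha\le1$ are included.
\medskip

\noindent\textit{Roughness and wandering exponents (Theorems \ref{thm:rough} and \ref{thm:wander}).} For all $\alpha\in(0,2)$, height increments over a distance $\ell\geq1$ are at most of order $t^\varepsilon\ell^{1/2}$. To prove this we integrate by parts along the translations of the noise. This produces an antisymmetric functional of two independent optimally controlled paths, and the functional is small because paths that come close can be made exchangeable by jumps. A bootstrap argument then shows that, for $\alpha<3/2$, the optimal control displaces the path by less than the stable noise does, by a power of the time.
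\medskip

\noindent\textit{Pullback convergence (Theorem \ref{thm:pull}).} Let $\alpha<3/2$ and start the interface flat at time $t_0$. As $t_0\to-\infty$, its increments converge in every $L^p$, at rate $(t-t_0)^{1/2-1/\alpha+\varepsilon}$, to a stationary functional of the past noise.
\medskip

\noindent\textbf{Background.} The KPZ equation was introduced in \cite{KPZ}. Mann and Woyczy\'nski \cite{MW} proposed its fractional version to describe surfaces on which atoms move by L\'evy flights, and left the scaling exponents undetermined. Katzav \cite{Ka} studied the roughness exponent $\chi$ and the dynamic exponent $z$ by a self-consistent expansion. For short-range noise, \cite[Table~I]{Ka} lists three candidate phases. The first is the linear one, with $z=\alpha$ and $\chi=(\alpha-d)/2$. The second is the usual KPZ phase, admissible when $\alpha$ exceeds the KPZ dynamic exponent, which is $3/2$ for $d=1$. The third, listed for $1<\alpha<2$ and $d>3\alpha-4$, is a strong coupling phase with $z=\alpha$ and $\chi=2-\alpha$. Transitions between the phases were suggested to be governed by the coupling constant. As Nicoli, Cuerno, and Castro \cite{NCC} point out, the expansion gives no criterion for choosing among the admissible phases. Our results decide the question for $\alpha<3/2$: only the linear phase occurs.

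The closest rigorous results concern one-dimensional particle systems with long jumps. Gon\c calves and Jara \cite{GJ} obtained fractional Ornstein--Uhlenbeck fluctuations for $\alpha<3/2$, and the same threshold appears in \cite{BGS,Se}, see also \cite{CCGO}. These systems are started from explicit product invariant measures, which \eqref{eq:kpz} does not have. For the classical KPZ equation with smooth noise, Edwards--Wilkinson limits are known at weak coupling in $d\ge3$ \cite{MU,DGRZ,LZ} and at vanishing coupling in $d=2$ \cite{CSZ}. Stationary solutions of the stochastic Burgers equation in the whole space are studied in \cite{BCK,BK,Du}. For nonlocal Hamilton--Jacobi equations, we refer to \cite{Im,JLR} for regularity, to \cite{KW} for the long-time behaviour without noise, and to \cite{JZ} for stochastic homogenization. We are not aware of an earlier fluctuation theorem for \eqref{eq:kpz} at fixed coupling.

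Several of our steps adapt known ideas. Bounding a wandering exponent by concentration and curvature goes back to Newman and Piza \cite{NP}, and shear invariance supplies the curvature as in \cite{BCK}. Gaussian integration by parts was applied to KPZ height increments by Gu and Quastel \cite{GQ}, for white noise in $d=1$ and through the Cole--Hopf transform. We pass from conditional means to moments by the dyadic argument behind L\^e's stochastic sewing lemma \cite{Le}. Estimating a density by discarding the drift on a final time interval is the method of \cite{DF}, and the use of a single jump for regularity or coupling appears in \cite{BL,SW}. From Jakobsen, Lien, and Rutkowski \cite{JLR} we take the classical solvability of our regularized equations. As in their Schauder estimates, the gain of regularity in Section \ref{sec:reg} comes from an $L^1$ bound on the gradient of the heat kernel.

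Section \ref{sec:setup} defines the solution and reduces the problem to a viscous equation on a large torus. The exponent bounds are proved in Section \ref{sec:exp}, large-scale regularity and pullback convergence in Section \ref{sec:reg}, and the scaling limit in Section \ref{sec:EW}. Section \ref{sec:rem} contains remarks on what is left open. Two auxiliary proofs are placed in Appendix \ref{sec:app}.
\medskip

\noindent\textbf{Notation.} The symbols $\mathbb P$, $\E$, and $\|\cdot\|_p$ refer to the white noise. The symbols $\bP$ and $\bE$ refer to a separate probability space carrying a L\'evy process $Z$ with generator $-(-\Delta)^{\alpha/2}$ and an independent standard Brownian motion $B$. We write $Z_{s,t}$ and $B_{s,t}$ for their increments and $\langle x\rangle=1+|x|$. The heat kernel of $-(-\Delta)^{\alpha/2}$ is $K_t$, and $P_tf=K_t*f$. By \cite{BG,BJ} and scaling,
\begin{align}\label{eq:K}
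K_t(x)\asymp\frac{t}{(t^{1/\alpha}+|x|)^{d+\alpha}},\qquad (t^{1/\alpha}+|x|)|\nabla K_t(x)|+t|\partial_tK_t(x)|\le CK_t(x).
\end{align}
Constants $C,c>0$ may change from line to line. They may depend on $d,\alpha,\nu,\varphi$, and on fixed exponents such as $p$ and $\varepsilon$.

\section{The control formula and a periodic approximation}\label{sec:setup}

In this section we define the solution, approximate it by classical solutions, and compute their derivative with respect to the noise. The following assumption is in force throughout the paper.
\medskip
\begin{itemize}
\item[\textbf{(N)}] $\varphi\in C^\infty(\R^d)$ is nonnegative, not identically zero, and supported in a ball $B(0,r_0)$.
\end{itemize}
\medskip
Where indicated, we also assume:
\medskip
\begin{itemize}
\item[\textbf{(L)}] $0<\alpha<3/2$.
\end{itemize}
\medskip

It is convenient to reverse time. We keep the letter $W$ for the reversed white noise on $\R\times\R^d$, and let $\mF_t$ be generated by its restriction to $[t,\infty)\times\R^d$. Stochastic integrals are It\^o integrals with respect to this backward filtration. For $s\le T$, the linear part of the solution is
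\[
\Psi^T(s,x)=\int_s^T\!\!\int_{\R^d}(e^{(r-s)\mL}\varphi)(x-y)\,W(dr,dy).
\]
As is usual for randomly forced Hamilton--Jacobi equations \cite{BK}, we define the solution by stochastic control.

\begin{definition}
For $s\le T$ and $x\in\R^d$, let
\begin{align}\label{eq:U}
U^T(s,x)=\Psi^T(s,x)+\sup_a\bE\int_s^T\Big(a_r\cdot\nabla\Psi^T(r,X^a_r)-\tfrac12|a_r|^2\Big)\,dr,
\end{align}
where $X^a_r=x+\int_s^ra_{r'}\,dr'+Z_{s,r}+\sqrt{2\nu}B_{s,r}$. The supremum is taken, for fixed $W$, over progressively measurable $a$ with $\bE\int_s^T|a_r|^2dr<\infty$. The solution started flat at time $t_0$ is $h_{t_0}(t,x)=U^{-t_0}(-t,x)$, and $h=h_0$.
\end{definition}

For $n>4r_0$, let $\T=\R^d/(2n\mathbb Z)^d$, identified with $[-n,n)^d$. Define $\Psi_n^T$ and $u^T$ in the same way as $\Psi^T$ and $U^T$, but with $W$ restricted to $\R\times\T$, with $\varphi$ periodized, and with $\nu$ replaced by $\nu_n=\nu+1/n$. We write $\mL_n$ for the resulting operator and keep the letter $\varphi$ for the periodization. Put $d_0=2+2d/\alpha$.

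\begin{lem}\label{lem:approx}
There is $C_0=C_0(d,\alpha)$ such that for $N\ge2$, $0\le T-s\le N$, $|x|\le N^{d_0}$, and $p<\infty$,
\[
\|u^T(s,x)-U^T(s,x)\|_p\le CN^{C_0}n^{-\alpha/16}.
\]
\end{lem}

The proof is in Appendix \ref{sec:app}. From now on $N$ is a large parameter and
\[
n=N^{16(C_0+d_0)/\alpha},
\]
so that the error in Lemma \ref{lem:approx} is $O(N^{-d_0})$. \emph{In every statement about $u^T$, all times lie in a window of length $N$.} The periodization $G_t$ of $K_t$ satisfies, by \eqref{eq:K}, for $1\le t\le3N$ and $|x|\le N^{d_0}$,
\begin{gather}
t^{1/\alpha}|\nabla\log G_t|+t|\partial_t\log G_t|\le C,\qquad cn^{-d-2}\le G_t\le C,\label{eq:G}\\
\|\mathbf 1_{\T}G_t(x-\cdot)-K_t(x-\cdot)\|_{L^2(\R^d)}\le CN^{-d_0}.\label{eq:GK}
\end{gather}

For a random variable $V$ and a deterministic number $v>0$, both depending on $N$ and on other parameters, we write
\[
V\prec v\qquad\text{if}\qquad\|V\|_p\le C_{p,\varepsilon}N^\varepsilon v\quad\text{for all }p<\infty,\ \varepsilon>0,
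\]
uniformly in the parameters. An event has \emph{overwhelming probability} if its complement has probability $O(N^{-j})$ for every $j$.

\begin{rem}\label{rem:prec}
(a) The relation $\prec$ is preserved under conditional expectations and products, and under taking the maximum of $N^C$ variables.
\smallskip

\noindent(b) If $V\prec v$, then for each $\varepsilon>0$ we have $|V|\le N^\varepsilon v$ with overwhelming probability. The converse holds whenever $V\prec N^Cv$ for some $C$.
\end{rem}

The function $v=u^T-\Psi^T_n$ is the value function associated with
\[
-\partial_sv=\mL_nv+H(s,x,\nabla v),\qquad v(T)=0,\qquad H(s,x,q)=\tfrac12|q+\nabla\Psi^T_n(s,x)|^2 .
\]
Almost surely $H$ is continuous, bounded at $q=0$, locally Lipschitz in $q$, and satisfies $|H(s,x,q)-H(s,x',q)|\le L(1+|q|)|x-x'|$ for some finite $L$. The operator $\mL_n$ has a nondegenerate second order part. Under these conditions \cite[Theorems 4.2 and 5.5(i)]{JLR} give a unique bounded classical solution. Its gradient is bounded, and its second derivatives are H\"older continuous in space for $s<T$ and of size $O((T-s)^{-1/2})$. By It\^o's formula this solution equals $v$, and the optimal path is the unique solution of
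\begin{align}\label{eq:X}
X_t=x+Z_{s,t}+Y_{s,t},\qquad Y_{s,t}=A_{s,t}+\sqrt{2\nu_n}B_{s,t},\qquad A_{s,t}=\int_s^t\nabla u^T(r,X_r)\,dr .
\end{align}
It is a strong Markov process on $\R^d$. We denote its law by $\bP^T_{s,x}$, and omit $T$ when no confusion can arise. For $s\le r\le T$ and $y\in\T$, let
\[
k^T(s,x;r,y)=\bE^T_{s,x}\varphi(X_r-y),\qquad \bar k^T(s,x;r,y)=\E[k^T(s,x;r,y)\mid\mF_r].
\]
Both kernels are nonnegative, and we set them equal to zero for $r\notin[s,T]$.

\begin{lem}\label{lem:basic}
(i) \ $\sup_{T-N\le s\le T}\|\nabla u^T(s,\cdot)\|_\infty\prec N^2$.
\smallskip

\noindent(ii) \ The Malliavin derivative of $u^T(s,x)$ is $k^T(s,x;\cdot,\cdot)$. For $s\le t\le T$,
\begin{align}\label{eq:CO}
u^T(s,x)-\E[u^T(s,x)\mid\mF_t]=\int_s^t\!\!\int_\T\bar k^T(s,x;r,y)\,W(dr,dy),
\end{align}
and the $L^p$ norm of this variable is at most $C_p(t-s)^{1/2}$. The last bound holds for every period, and hence also for $U^T$.
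\end{lem}

\begin{proof}
\emph{(i)} \ Apply Kolmogorov's criterion to the Gaussian field $\Psi^T_n$ on each of the $N^C$ unit cubes of $[T-N,T]\times\T$. This gives $\Xi:=\sup(|\nabla\Psi_n^T|+|\nabla^2\Psi^T_n|)\prec N^{1/2}$. The optimal control has nonnegative payoff, so $\bE\int|a_r|dr\le2N\Xi$. Using the same control from a nearby starting point, we get $|\nabla v|\le2N\Xi^2$.
\smallskip

\noindent\emph{(ii)} \ Let $\mathcal H=L^2([s,T]\times\T)$ and shift $\dot W$ by $f\in\mathcal H$. By It\^o's formula, the right-hand side of \eqref{eq:U} for a fixed control changes by $\bE\int_s^T(\varphi*f_r)(X^a_r)\,dr$. Hence $F=u^T(s,x)$ satisfies
\[
\langle k,f\rangle_{\mathcal H}\le F(W+f)-F(W)\le\|\varphi\|_{L^2}(T-s)^{1/2}\|f\|_{\mathcal H}.
\]
A functional that is Lipschitz along $\mathcal H$ belongs to every space $\mathbb D^{1,p}$, and for each $f$ its derivative in the direction $f$ exists almost surely and equals $\langle DF,f\rangle$ \cite{ES}. The lower bound, used for positive and negative multiples of $f$, forces $DF=k$. Now \eqref{eq:CO} is the Clark--Ocone formula \cite{Nu}. The moment bound follows from the Burkholder--Davis--Gundy (BDG) inequality, since $\|\bar k(s,x;r,\cdot)\|_{L^2(\T)}\le\|\varphi\|_{L^2}$.
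\end{proof}

We will also need to single out some jumps of $Z$. By \eqref{eq:K} there is $c_0>0$ such that $c_0\vartheta^{-1}K_\vartheta$ lies below the L\'evy density of $Z$ for every $\vartheta>0$. Thus $Z$ contains an independent compound Poisson summand with rate $\lambda=c_0/\vartheta$ and jump density $K_\vartheta$. If $S$ is its first jump time after $s$, the compensation formula gives, for bounded measurable $f$,
\begin{align}\label{eq:jump}
\bE_{s,x}[f(S,X_S);\,S\le t]=\lambda\int_s^t\bE_{s,x}[(P_\vartheta f)(r,X_r);\,S>r]\,dr .
\end{align}

\section{Roughness and wandering exponents}\label{sec:exp}

In this section we bound the increments of the height and the displacement $Y$ in \eqref{eq:X}. The first result does not use (L).

\begin{thm}[Roughness]\label{thm:rough}
Assume \emph{(N)} and $\alpha\in(0,2)$. Then for $p<\infty$, $\varepsilon>0$, $t\ge0$, and $|x-x'|\ge1$,
\[
\|h(t,x)-h(t,x')\|_p\le C(1+t)^\varepsilon|x-x'|^{1/2}.
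\]
\end{thm}

\begin{thm}[Wandering]\label{thm:wander}
Assume \emph{(N)} and \emph{(L)}. Then there is $\zeta\in(\frac12,\frac34]$ with $\zeta<1/\alpha$ such that for every $m\ge2$,
\begin{align}\label{eq:wander}
\sup_{T-N\le s\le t\le T}\ \sup_{x}\ (1+t-s)^{-\zeta}\big(\bE^T_{s,x}|Y_{s,t}|^m\big)^{1/m}\prec1 .
\end{align}
\end{thm}

The proofs go through the following property, which depends on an exponent $\beta\in(0,\frac12]$:
\begin{align}\tag{$F_\beta$}
u^T(s,x)-\E[u^T(s,x)\mid\mF_t]\prec(t-s)^\beta\qquad\text{for all }s<t\le T\text{ and }x .
\end{align}
By Lemma \ref{lem:basic}, $(F_{1/2})$ holds. We use three lemmas, valid for all $\alpha\in(0,2)$.

\begin{lem}\label{lem:shear}
If $(F_\beta)$ holds, then \eqref{eq:wander} holds with $\zeta=(1+\beta)/2$.
\end{lem}

\begin{lem}\label{lem:half}
We have $u^T(s,x)-u^T(s,x')\prec|x-x'|^{1/2}$.
\end{lem}

\begin{lem}\label{lem:boot}
If $(F_\beta)$ holds and $\zeta=(1+\beta)/2\ge1/\alpha$, then $(F_{\zeta/2})$ holds.
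\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:rough}]
By stationarity we may take $x'=0$. Let $N=t+C$. For $|x|\le N$ we use Lemmas \ref{lem:approx} and \ref{lem:half}. For $|x|>N$ we use $\|h(t,x)-\E h(t,0)\|_p\le Ct^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wander}]
Let $\beta_0=\frac12$, $\zeta_j=(1+\beta_j)/2$, and $\beta_{j+1}=\zeta_j/2$. Then $\beta_j\downarrow\frac13$ and $\zeta_j\downarrow\frac23$. By (L) there is a first $j$ with $\zeta_j<1/\alpha$. Applying Lemma \ref{lem:boot} $j$ times gives $(F_{\beta_j})$, and Lemma \ref{lem:shear} concludes the proof.
\end{proof}

The three lemmas are proved in the next three subsections.

\subsection{Shear invariance and the displacement of optimal paths}

\begin{proof}[Proof of Lemma \ref{lem:shear}]
\textbf{Step 1: An inequality for the mean displacement.} Fix $s<t\le T$ and $q\in\R^d$. Put $\tau=t-s$ and $\bar A(s,t,x)=\bE_{s,x}A_{s,t}$. Let $W_q$ be the image of $W$ under the map $(r,y)\mapsto(r,y+q(t-r)^+)$ of $\R\times\T$. It is a white noise that agrees with $W$ after time $t$. Let $u_q$ be the solution $u^T$ built from $W_q$. Given $\mF_t$, the fields $u_q$ and $u$ have the same law, so $(F_\beta)$ implies
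\begin{align}\label{eq:uq}
u_q(s,x)-u(s,x)\prec\tau^\beta .
\end{align}
For $r\le t$, the function $u_q(r,x+q(t-r))$ solves the equation of $u$, with the same noise, but with an additional transport term $q\cdot\nabla$. The noise therefore cancels in $w(r,x)=u_q(r,x+q(t-r))-u(r,x)$. We get $w(t)=0$ and
\[
-(\partial_r+\mL_n+\nabla u\cdot\nabla)w=\tfrac12|\nabla w|^2+q\cdot\nabla w+q\cdot\nabla u\ge q\cdot\nabla u-\tfrac12|q|^2 .
\]
It\^o's formula along $X$ yields
\begin{align}\label{eq:tilt}
q\cdot\bar A(s,t,x)\le u_q(s,x+q\tau)-u(s,x)+\tfrac12\tau|q|^2 .
\end{align}

\noindent\textbf{Step 2: Increments.} We claim that
\begin{align}\label{eq:chi}
u(s,x+y)-u(s,x)\prec|y|^{\beta/\zeta}.
\end{align}
Let $E(x,y)=(2u(s,x)-u(s,x+y)-u(s,x-y))^+$. Add \eqref{eq:tilt} for $q=y/\tau$ and $q=-y/\tau$, and use \eqref{eq:uq}. This gives $E(x,y)\prec\tau^\beta+|y|^2/\tau$ for $0<\tau\le T-s$. If $|y|^{1/\zeta}\le T-s$, the choice $\tau=|y|^{1/\zeta}$ gives $E(x,y)\prec|y|^{\beta/\zeta}$. Otherwise the same bound follows from $(F_\beta)$ with $t=T$, because $\E u(s,x)$ does not depend on $x$. Next,
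\[
u(s,x+y)-u(s,x)\le\tfrac12\big(u(s,x+2y)-u(s,x)\big)+\tfrac12E(x+y,y).
\]
Since $u(s,\cdot)$ is bounded, iteration bounds the left-hand side by $\sum_{j\ge0}2^{-j-1}E(x+2^jy,2^jy)$. As $\beta<\zeta$, this sum is $\prec|y|^{\beta/\zeta}$. Exchanging $x$ and $x+y$ gives the lower bound.
\smallskip

\noindent\textbf{Step 3: A uniform bound on $\bar A$.} Take $q=\pm\tau^{\zeta-1}e_i$, where $e_i$ is a coordinate vector. By \eqref{eq:uq} and \eqref{eq:chi}, the right-hand side of \eqref{eq:tilt} is $\prec\tau^\beta$. Its Lipschitz constant in $x$ is $\prec N^2$ by Lemma \ref{lem:basic}(i). A net of mesh $N^{-6}$ in $\T$ then shows that
\[
\sup_x|\bar A(s,t,x)|\prec\tau^{\beta+1-\zeta}=\tau^\zeta\qquad\text{for }\tau\ge N^{-8}.
\]
For $\tau<N^{-8}$ we have $\tau^{-\zeta}|\bar A|\le N^{-2}\|\nabla u\|_\infty$, since $\zeta\le\frac34$. Hence
\[
\Theta:=\sup_I\sup_x|I|^{-\zeta}|\bar A(I,x)|\prec1,
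\]
where $I$ ranges over all dyadic subintervals of $[T-N,T]$.
\smallskip

\noindent\textbf{Step 4: Moments.} Fix a dyadic interval $I$, and let $X$ start at or before $\min I$. Let $\Sigma_j$ be the sum of $\bar A(J,X_{\min J})$ over the $2^j$ dyadic subintervals $J\subset I$ of length $2^{-j}|I|$. By the Markov property, $\Sigma_{j+1}-\Sigma_j$ is a sum of $2^j$ martingale differences, each bounded by $3\Theta(2^{-j}|I|)^\zeta$. Burkholder's inequality gives
\[
(\bE|\Sigma_{j+1}-\Sigma_j|^m)^{1/m}\le C\Theta|I|^\zeta2^{-j(\zeta-1/2)} .
\]
Likewise $A_I-\Sigma_j$ is a sum of $2^j$ martingale differences bounded by $2^{1-j}|I|\|\nabla u\|_\infty$, so it tends to zero in $L^m(\bP)$. Since $\zeta>\frac12$, we obtain $(\bE|A_I|^m)^{1/m}\le C\Theta|I|^\zeta$. Up to its endpoints, any interval is a union of nonoverlapping dyadic intervals, with at most two of each length. So the same bound holds for all intervals. The Brownian part of $Y_{s,t}$ is of order $(t-s)^{1/2}$, and \eqref{eq:wander} follows.
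\end{proof}

\subsection{Integration by parts along translations}

\begin{proof}[Proof of Lemma \ref{lem:half}]
Fix a unit vector $e$. The covariance $R(z)=\int_\T\varphi(z+y)\varphi(y)\,dy$ is even and periodic. Thus $f=-\partial_eR$ is odd, and $f(z)=0$ when the distance in $\T$ from $z$ to $0$ exceeds $2r_0$. Let
\[
J(s,x,x')=\int_s^T\bE f(X_r-X'_r)\,dr,
\]
where, for fixed $W$, the paths $X$ and $X'$ are independent with laws $\bP_{s,x}$ and $\bP_{s,x'}$. Then $J$ is periodic in each space variable and $J(s,x,x')=-J(s,x',x)$.
\smallskip

\noindent\textbf{Step 1: We have $J^*:=\sup|J|\prec1$.} Here the supremum is over $T-N\le s\le T$ and all $x,x'$. Let $\Lambda$ be the supremum of $1+\bE_{s,x}|Y_{s,t}|$ over $x$ and $0\le t-s\le1$. By $(F_{1/2})$ and Lemma \ref{lem:shear}, $\Lambda\prec1$.

Stop the pair $(X,X')$ when its distance in $\T$ first becomes at most $2r_0$. The strong Markov property and periodicity show that $J^*$ is also the supremum of $|J(s,x,x')|$ over $|x-x'|\le2r_0$. Take such a pair. If $s>T-1$, then $|J(s,x,x')|\le\|f\|_\infty$. Otherwise we use \eqref{eq:jump} with $\vartheta=1$. For $r\in[s,s+1]$ and either starting point, Markov's inequality gives
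\[
\bP(S>r,\ |X_r-x|\le C\Lambda)\ge\tfrac12e^{-c_0}.
\]
So for either starting point, $(S,X_S)$ has density at least $c\Lambda^{-d-\alpha}$ on $[s,s+1]\times B(x,1)$. By the strong Markov property, the laws $\mu$ and $\mu'$ of $X_{s+1}$ and $X'_{s+1}$ both dominate one measure $\mu_0$ of mass $\eta=c\Lambda^{-d-\alpha}$. Antisymmetry gives $\iint J(s+1,\cdot,\cdot)\,d\mu_0\,d\mu_0=0$, and $\mu\otimes\mu'-\mu_0\otimes\mu_0$ is a nonnegative measure of mass $1-\eta^2$. Therefore
\[
|J(s,x,x')|\le\|f\|_\infty+(1-\eta^2)J^* .
\]
Since $J^*\le N\|f\|_\infty$ is finite, we conclude that $J^*\le\|f\|_\infty\eta^{-2}\prec1$.
\smallskip

\noindent\textbf{Step 2: Moments of the increments.} Write $k^x=k(s,x;\cdot,\cdot)$. Moving $x$ in the direction $e$ amounts to translating the white noise, and the translation group on $\mathcal H=L^2([s,T]\times\T)$ has generator $-\partial_e$. The norm $\|\partial_ek^x\|_{\mathcal H}$, with the derivative taken in $y$, is bounded. Lemma \ref{lem:ibp} therefore gives, for $\Gamma\in\mathbb D^{1,2}$,
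\[
\E[\partial_eu(s,x)\,\Gamma]=-\E\langle\partial_ek^x,D\Gamma\rangle_{\mathcal H}.
\]
Differentiation under the expectation is justified by Lemma \ref{lem:basic}(i). Let $V=u(s,x)-u(s,x')$ and $\Gamma=V^{2m-1}$ with $m\in\mathbb N$. We have $DV=k^x-k^{x'}$, and
\[
\langle\partial_ek^x,k^x\rangle_{\mathcal H}=0,\qquad\langle\partial_ek^x,k^{x'}\rangle_{\mathcal H}=J(s,x,x').
\]
Differentiating in $x$, we find that
\[
\partial_e\E V^{2m}=2m(2m-1)\,\E\big[V^{2m-2}J(s,x,x')\big]\le2m(2m-1)\|V\|_{2m}^{2m-2}\|J^*\|_m .
\]
We take $e$ parallel to $x-x'$ and integrate along the segment from $x'$ to $x$. This gives $\|V\|_{2m}^2\le4m\|J^*\|_m|x-x'|$, and Step 1 completes the proof.
\end{proof}

\subsection{Improving the fluctuation exponent}

The height at a point is close to a spatial average by Lemma \ref{lem:half}. We show that the average fluctuates much less than the height, once its radius exceeds the distance travelled by optimal paths.

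\begin{proof}[Proof of Lemma \ref{lem:boot}]
For $t-s\le1$ the claim follows from $(F_{1/2})$. Fix $s_0$ and $t$ with $\tau=t-s_0\ge1$, as well as $p\ge2$ and $\varepsilon\in(0,\frac1{12})$. Let $\ell_i=N^{i\varepsilon}\tau^\zeta$ for $i=1,2,3$, so that $\ell_3\le N$. Set
\[
\nn{f}=\Big\|\Big(\int_{s_0}^t\!\int_\T f(r,y)^2\,dy\,dr\Big)^{1/2}\Big\|_p,\qquad Q=\sup_{s_0\le s\le t}\sup_x\ \nn{\bar k(s,x)}\le C\tau^{1/2}.
\]
By \eqref{eq:CO} and the BDG inequality, $\nn{\bar k(s,x)}$ is comparable to $\|u(s,x)-\E[u(s,x)\mid\mF_t]\|_p$. Let $\av$ denote the average over $x'\in B(x,\ell_3)$. Lemma \ref{lem:half} gives $\|u(s,x)-\av u(s,x')\|_p\le CN^\varepsilon\ell_3^{1/2}$. Using the BDG inequality once more,
\begin{align}\label{eq:av}
\nn{\bar k(s,x)}\le CN^\varepsilon\ell_3^{1/2}+C\,\nn{\av\bar k(s,x')}.
\end{align}

Let $S_1$ be the first time after $s$ at which $Z$ has a jump longer than $\ell_1$. For a path started at $(s,x')$, consider the events
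\[
E_1=\{|X_r-x'|\le\ell_2\},\qquad E_2=\{S_1\le r,\ |Y_{s,S_1}|\le\ell_1\},\qquad E_3=(E_1\cup E_2)^c .
\]
Put $k_i(s,x';r,y)=\bE_{s,x'}[\varphi(X_r-y);E_i]$ and $\bar k_i=\E[k_i\mid\mF_r]$. Since $\varphi\ge0$, we have $0\le\bar k\le\bar k_1+\bar k_2+\bar k_3$.

The kernel $\bar k_1$ is at most $\bar k$, and it vanishes unless $x'$ is within distance $\ell_2+r_0$ of $y$ in $\T$. By the Cauchy--Schwarz inequality, $(\av\bar k_1)^2\le C(\ell_2/\ell_3)^d\av(\bar k^2)$. Hence
\[
\nn{\av\bar k_1}\le CN^{-\varepsilon d/2}Q .
\]

For $k_2$, let $\vartheta=\ell_1^\alpha$. The assumption $\alpha\zeta\ge1$ gives $\tau/\vartheta\le N^{-\varepsilon\alpha}$. For $|z|>\ell_1$ and $|a|\le\ell_1$, the L\'evy density at $z$ is at most $C\vartheta^{-1}K_\vartheta(z+a)$. The strong Markov property at $S_1$ and the compensation formula give
\begin{align*}
k_2(s,x';r,y)&\le\frac C\vartheta\int_s^r\!\!\int_{\R^d}\bE K_\vartheta(z-x'-Z_{s,s'})\,k(s',z;r,y)\,dz\,ds'\\
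&=\frac C\vartheta\int_s^r\!\!\int_{\R^d}K_{\vartheta+s'-s}(z-x')\,k(s',z;r,y)\,dz\,ds' .
\end{align*}
The weights are deterministic, so the inequality survives conditioning on $\mF_r$. By Minkowski's inequality,
\[
\nn{\bar k_2(s,x')}\le CN^{-\varepsilon\alpha}Q .
\]

Finally, let $\hat Z$ be $Z$ with its jumps longer than $\ell_1$ removed. By scaling, $\bE|\hat Z_{s,r}|^m\le C\ell_1^m$ for $r-s\le\vartheta$ and every $m$. Separating the cases $S_1>r$ and $S_1\le r$, we get
\[
\bP_{s,x'}(E_3)\le\bP_{s,x'}(|\hat Z_{s,r}|+|Y_{s,r}|>\ell_2)+\frac C\vartheta\int_s^r\bP_{s,x'}(|Y_{s,s'}|>\ell_1)\,ds' .
\]
By Lemma \ref{lem:shear} and Markov's inequality with $m>1/\varepsilon$, this is $\prec N^{-1}$. Since $\|k_3(s,x';r,\cdot)\|_{L^2(\T)}\le\|\varphi\|_{L^2}\bP_{s,x'}(E_3)$, it follows that $\nn{\bar k_3(s,x')}\le C$.

Inserting the three bounds in \eqref{eq:av}, we obtain
\[
Q\le CN^{3\varepsilon}\tau^{\zeta/2}+C(N^{-\varepsilon d/2}+N^{-\varepsilon\alpha})Q .
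\]
For large $N$ the last term is absorbed on the left. As $p$ and $\varepsilon$ were arbitrary, $(F_{\zeta/2})$ follows.
\end{proof}

\section{Large-scale regularity and pullback convergence}\label{sec:reg}

In this section and the next we assume (N) and (L). We fix $\zeta$ from Theorem \ref{thm:wander} and put $\delta=1/\alpha-\zeta>0$. For small $\varepsilon>0$, let $\mG^T_\varepsilon$ be the event that
\begin{align}\label{eq:good}
\bP^T_{s,x}\big(|Y_{s,t}|>N^\varepsilon(1+t-s)^\zeta\big)\le n^{-d-4}\qquad\text{for all }T-N\le s\le t\le T\text{ and all }x .
\end{align}
Since $n$ is a fixed power of $N$, Theorem \ref{thm:wander} and Markov's inequality show that $\mG^T_\varepsilon$ has overwhelming probability. When working on this event, we always take $N$ large depending on $\varepsilon$.

\subsection{The regularizing effect of the jumps}

We first compare the law of the optimal path, averaged over a mesoscopic scale, with the stable law.

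\begin{lem}\label{lem:dens}
On $\mG^T_\varepsilon$ the following bounds hold for all $s\le t\le T$ and all $x,y$.
\smallskip

\noindent(i) \ If $N^{\varepsilon/\delta}\le\vartheta\le N$, then \ $\bE_{s,x}G_\vartheta(X_t-y)=\exp\big(O(N^\varepsilon\vartheta^{-\delta})\big)\,G_{\vartheta+t-s}(x-y)$.
\smallskip

\noindent(ii) \ $k(s,x;t,y)\le N^{C\varepsilon}G_{1+t-s}(x-y)$, with $C$ independent of $\varepsilon$.
\smallskip

\noindent In particular, $k(s,x;t,y)\prec G_{1+t-s}(x-y)$.
\end{lem}

\begin{proof}
\emph{(i)} \ Suppose first that $t-s\le\vartheta$. If $|Y_{s,t}|\le2N^\varepsilon\vartheta^\zeta$, then by \eqref{eq:G},
\[
G_\vartheta(X_t-y)=\exp\big(O(N^\varepsilon\vartheta^{-\delta})\big)\,G_\vartheta(x+Z_{s,t}-y).
\]
We take expectations. By \eqref{eq:good}, the remaining paths cause an additive error $O(n^{-d-4})$. By the lower bound in \eqref{eq:G} this is a relative error $O(n^{-2})$, which is much smaller than $\vartheta^{-\delta}$.

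In general, let $\vartheta_j=\min(2^j\vartheta,\vartheta+t-s)$ and $t_j=t+\vartheta-\vartheta_j$. Then $t_0=t$, $t_j=s$ for large $j$, and $t_j-t_{j+1}\le\vartheta_j\le2N$. As long as $t_j>s$, the argument above and the Markov property at time $t_{j+1}$ give
\[
\bE_{s,x}G_{\vartheta_j}(X_{t_j}-y)=\exp\big(O(N^\varepsilon(2^j\vartheta)^{-\delta})\big)\,\bE_{s,x}G_{\vartheta_{j+1}}(X_{t_{j+1}}-y).
\]
The errors form a geometric series.
\smallskip

\noindent\emph{(ii)} \ Take $\vartheta=N^{\varepsilon/\delta}$. By \eqref{eq:K} and \eqref{eq:G}, $\varphi\le CG_1\le C\vartheta^CG_\vartheta$ and $G_{\vartheta+t-s}\le\vartheta^CG_{1+t-s}$. Now apply (i). The last claim follows from Remark \ref{rem:prec}(b), because $k\le\|\varphi\|_\infty$.
\end{proof}

The next lemma is a Duhamel formula with respect to the jumps in \eqref{eq:jump}. It is important that the measure $\pi$ does not depend on the drift.

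\begin{lem}\label{lem:duh}
Let $\vartheta\ge1$ and $t=s+N^\varepsilon\vartheta\le T$. There is a deterministic measure $\pi\ge0$ on $[s,t]\times\R^d$, of mass at most one and depending only on $s,t,\vartheta$, with the following property. On $\mG^T_\varepsilon$, if $w\in C([s,t]\times\T)$ and $w(r,X_r)$ is a $\bP^T_{s,x}$-submartingale, then
\[
w(s,x)\le\int\sup_{|a|\le2N^{2\varepsilon}\vartheta^\zeta}(P_\vartheta w)(r,x+z+a)\,\pi(dr,dz)+n^{-d-3}\|w\|_\infty .
\]
For a supermartingale, the corresponding lower bound holds with an infimum.
\end{lem}

\begin{proof}
Optional stopping at $\min(S,t)$ and \eqref{eq:jump} give
\[
w(s,x)\le\lambda\int_s^t\bE_{s,x}\big[(P_\vartheta w)(r,x+Z_{s,r}+Y_{s,r});\,S>r\big]\,dr+e^{-c_0N^\varepsilon}\|w\|_\infty .
\]
By \eqref{eq:good}, replacing $Y_{s,r}$ by zero when $|Y_{s,r}|>2N^{2\varepsilon}\vartheta^\zeta$ changes the right-hand side by at most $2c_0N^\varepsilon n^{-d-4}\|w\|_\infty$. The claim follows with $\pi(dr,dz)=\lambda\,\bP(S>r,\,Z_{s,r}\in dz)\,dr$. For the lower bound, consider $-w$.
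\end{proof}

\subsection{Dependence on the initial time}

We now show that the interface forgets when it was started.

\begin{thm}[Pullback convergence]\label{thm:pull}
Assume \emph{(N)} and \emph{(L)}. Let $s\le t<T\le T'$, $\theta=T-t\ge\max(1,t-s)$, and $w=U^{T'}-U^T$. Then for $p<\infty$ and $\varepsilon>0$,
\smallskip

\noindent(i) \ $\|w(t,x)-w(t,x')\|_p\le C\langle x-x'\rangle\,\theta^{\frac12-\frac1\alpha+\varepsilon}$,
\smallskip

\noindent(ii) \ $\|w(s,x)-\E[w(s,x)\mid\mF_t]\|_p\le C(1+t-s)\,\theta^{-1/6}$.
\smallskip

\noindent In particular, $h_{t_0}(t,x)-h_{t_0}(t,x')$ converges in $L^p$ as $t_0\to-\infty$.
\end{thm}

The limit is a function of the noise up to time $t$, and its law is invariant under space-time translations. We deduce the theorem from its periodic version.

\begin{lem}\label{lem:forget}
Let $s\le t<T\le T'\le s+N$, $\theta=T-t\ge1$, and $w=u^{T'}-u^T$. Then
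\[
\sup_{|x-x'|\le1}|w(t,x)-w(t,x')|\prec\theta^{\frac12-\frac1\alpha},\qquad w(s,x)-\E[w(s,x)\mid\mF_t]\prec(1+t-s)\,\theta^{\frac12-\frac1\alpha}.
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:pull}]
By stationarity and the triangle inequality we may take $x=0$ and $|x'|\le1$. If $T'\le T+\theta$, both bounds follow from Lemmas \ref{lem:approx} and \ref{lem:forget} with $N=3\theta+C$, since $\frac12-\frac1\alpha<-\frac16$. For larger $T'$ we sum over the intermediate terminal times $t+2^j\theta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:forget}]
By the same summation we may assume $T'\le T+\theta$. Subtracting a deterministic constant, we may also assume $\E w(T,x)=0$. Before time $T$ the noise cancels in $w$, and
\[
(\partial_r+\mL_n+\nabla u^{T'}\cdot\nabla)w=\tfrac12|\nabla w|^2,\qquad(\partial_r+\mL_n+\nabla u^{T}\cdot\nabla)w=-\tfrac12|\nabla w|^2 .
\]
Hence $w(r,X_r)$ is a submartingale under $\bP^{T'}$ and a supermartingale under $\bP^T$. In particular, the supremum $\|w\|_\infty$ over $[s,T]\times\T$ equals $\|w(T,\cdot)\|_\infty$. Lemma \ref{lem:basic} and a net argument give $\|w\|_\infty\prec\theta^{1/2}$.

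We work on $\mG^T_\varepsilon\cap\mG^{T'}_\varepsilon$. Fix $J\in\mathbb N$ and let
\[
\vartheta_0=\frac{\theta}{JN^\varepsilon},\qquad\vartheta_{i+1}=\vartheta_i^{\alpha\zeta},\qquad R_i=\vartheta_i^{1/\alpha},\qquad\text{so that}\quad R_{i+1}=\vartheta_i^\zeta .
\]
If $\vartheta_0<1$, then $\theta\le JN^\varepsilon$ and the bound on $\|w\|_\infty$ is enough. Otherwise $1\le\vartheta_{i+1}\le\vartheta_i$. Let $\omega_i$ be the supremum of $|w(r,x)-w(r,x')|$ over $|x-x'|\le R_i$ and $t\le r\le T-i\theta/J$. For such $r$, the identity $\int\nabla K_{\vartheta_i}=0$ and \eqref{eq:K} give
\[
\|\nabla P_{\vartheta_i}w(r,\cdot)\|_\infty\le\omega_i\int_{\R^d}|\nabla K_{\vartheta_i}(z)|\,\langle z/R_i\rangle\,dz\le C\omega_i/R_i .
\]
Apply Lemma \ref{lem:duh} with $\vartheta=\vartheta_i$, which uses a time interval of length at most $\theta/J$. We take the upper bound at $x$ with $\bP^{T'}$ and the lower bound at $x'$ with $\bP^T$. The measure $\pi$ is the same in both bounds, so
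\[
\omega_{i+1}\le CN^{2\varepsilon}\frac{R_{i+1}}{R_i}\,\omega_i+2n^{-d-3}\|w\|_\infty,\qquad0\le i<J .
\]
Since $\omega_0\le2\|w\|_\infty$ and $n^{-d-3}\le1/R_0$, it follows that
\[
\omega_J\le C_JN^{2J\varepsilon}\frac{R_J}{R_0}\|w\|_\infty,\qquad1\le R_J\le N^{(\alpha\zeta)^J/\alpha}.
\]
Recall that $\alpha\zeta<1$. Choosing first $J$ large and then $\varepsilon$ small proves the first claim, by Remark \ref{rem:prec}(b).

For the second claim, note that $\bE^T_{s,x}w(t,X_t)\le w(s,x)\le\bE^{T'}_{s,x}w(t,X_t)$. Each of these expectations differs from $(P_{t-s}w)(t,x)$ by at most
\[
(1+\bE|Y_{s,t}|)\sup_{|z-z'|\le1}|w(t,z)-w(t,z')|\prec(1+t-s)\,\theta^{\frac12-\frac1\alpha}.
\]
As $(P_{t-s}w)(t,x)$ is $\mF_t$-measurable, the proof is complete.
\end{proof}

\section{The Edwards--Wilkinson limit and the growth of the variance}\label{sec:EW}

In this section we identify the scaling limit. We call a compactly supported finite signed measure $\mu$ on $\R^d$ \emph{admissible} if there is $\gamma\in[0,1)$ such that
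\[
\big\|K_r*|\mu|\big\|_{L^2}^2\le Cr^{-\gamma},\qquad0<r\le2 .
\]
Measures with a bounded density and compact support are admissible. If $d<\alpha$, so are point masses. Let
\[
h_N(t,\mu)=N^{\frac12(\frac d\alpha-1)}\int\big(h(Nt,N^{1/\alpha}x)-\E h(Nt,0)\big)\,\mu(dx).
\]

\begin{thm}[Edwards--Wilkinson limit]\label{thm:EW}
Assume \emph{(N)} and \emph{(L)}. There is $\sigma=\sigma(d,\alpha,\nu,\varphi)$ with $\int\varphi\le\sigma<\infty$ such that for all $t_1,\dots,t_j>0$ and all admissible $\mu_1,\dots,\mu_j$,
\[
\big(h_N(t_i,\mu_i)\big)_{i\le j}\ \longrightarrow\ \Big(\sigma\int_0^{t_i}\!\!\int_{\R^d}(K_{t_i-r}*\mu_i)(y)\,W(dr,dy)\Big)_{i\le j}\qquad\text{as }N\to\infty,
\]
in law and with all moments.
\end{thm}

\begin{thm}[Growth of the variance]\label{thm:var}
Assume \emph{(N)} and \emph{(L)}, and let $\sigma$ be as above. Then, as $t\to\infty$:
\smallskip

\noindent(i) \ If $d=1<\alpha$, then $\Var h(t,x)\sim\frac{\alpha}{\alpha-1}\sigma^2K_2(0)\,t^{1-1/\alpha}$.
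\smallskip

\noindent(ii) \ If $d=\alpha=1$, then $\Var h(t,x)=\frac{\sigma^2}{2\pi}\log t+O(1)$.
\smallskip

\noindent(iii) \ If $d>\alpha$, then $\Var h(t,x)=O(1)$. Moreover, $h_{t_0}(t,x)-\E h_{t_0}(t,x)$ converges in $L^2$ as $t_0\to-\infty$.
\end{thm}

Both results follow from a factorization of the integrand in \eqref{eq:CO} into the stable kernel and a stationary field. Let
\[
\kappa=\frac1{24+12d/\alpha},\qquad\tau=N^\kappa,\qquad M=N^{1/2},
\]
and define
\[
m_N(r,y)=\int_{r-\tau-1}^{r-\tau}\int_\T\bar k^{s'+M}(s',z;r,y)\,dz\,ds',\qquad\sigma_N=\|m_N(0,0)\|_2 .
\]
The field $m_N$ is stationary in $(r,y)$, and $m_N(r,\cdot)$ depends only on the noise in the time interval $[r,r+M]$. Lemma \ref{lem:dens} gives $m_N(r,y)\prec1$. By stationarity, $\E\bar k(s',z;r,y)$ depends on $z$ and $y$ only through $z-y$, so $\E m_N=\int\varphi$. Hence $\int\varphi\le\sigma_N\le C_\varepsilon N^\varepsilon$.

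\begin{lem}\label{lem:fact}
Let $0\le T-s\le N$, let $\mu$ be a finite signed measure, and let
\[
\mathcal E(r,y)=\int\big(\bar k^T(s,x;r,y)-m_N(r,y)\,G_{1+r-s}(x-y)\big)\,\mu(dx).
\]
There is $c>0$ such that for every interval $I\subset[s+\tau^2,T-M]$ of length at least one,
\begin{align}\label{eq:fact}
\int_I\int_\T\E\,\mathcal E(r,y)^2\,dy\,dr\le CN^{-c}\int_I\big\|G_{1+r-s}*|\mu|\big\|_{L^2(\T)}^2\,dr .
\end{align}
For an arbitrary interval $I\subset[s,T]$ and $\varepsilon>0$, \eqref{eq:fact} holds with $N^\varepsilon$ in place of $N^{-c}$.
\end{lem}

We first derive the theorems and then prove the lemma.

\begin{proof}[Proof of Theorem \ref{thm:EW}]
It suffices to study $F=\sum_ih_N(t_i,\mu_i)$. By self-similarity of the limit we may assume that all $t_i\le1$. Fix an exponent $\gamma<1$ that works for all $\mu_i$. In this proof the constants may depend on the $\mu_i$.
\smallskip

\noindent\textbf{Step 1: Reduction to a martingale.} Let $s_i=-Nt_i$, and define $\Phi=\sum_i\Phi_i$ on $[-N,0]\times\T$ by
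\[
\Phi_i(r,y)=\mathbf 1_{s_i<r<0}\,N^{\frac12(\frac d\alpha-1)}\int G_{1+r-s_i}(N^{1/\alpha}x-y)\,\mu_i(dx).
\]
Define $\Phi_i^*$ in the same way with $|\mu_i|$. By scaling and \eqref{eq:GK},
\[
\|\Phi_i^*(r,\cdot)\|^2_{L^2(\T)}\le\frac CN\Big(\frac{1+r-s_i}N\Big)^{-\gamma},\qquad s_i<r<0.
\]
Consequently, for intervals $I$ of length at most $2M$,
\begin{align}\label{eq:spread}
\int_{-N}^0\|\Phi_i^*(r,\cdot)\|^2_{L^2(\T)}\,dr\le C,\qquad\int_I\|\Phi_i^*(r,\cdot)\|^2_{L^2(\T)}\,dr\le CN^{-(1-\gamma)/2}.
\end{align}
Dominated convergence also gives
\[
\|\Phi\|_{L^2}^2\longrightarrow v:=\int_0^1\Big\|\sum_i\mathbf 1_{r<t_i}K_{t_i-r}*\mu_i\Big\|_{L^2(\R^d)}^2\,dr .
\]
In $F$ we replace $U^0$ by $u^0$, using Lemma \ref{lem:approx}, and apply \eqref{eq:CO} with $t=T=0$. For each $i$ we use \eqref{eq:fact} on $[s_i+\tau^2,-M]$. On the two remaining intervals we use the last statement of Lemma \ref{lem:fact} and \eqref{eq:spread}. By It\^o's isometry,
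\begin{align}\label{eq:mart}
\|F-F'\|_2\le CN^{-c},\qquad\text{where}\quad F'=\int_{-N}^0\int_\T\Phi(r,y)\,m_N(r,y)\,W(dr,dy).
\end{align}

\noindent\textbf{Step 2: Convergence of $\sigma_N$.} By \eqref{eq:mart} and stationarity of $m_N$,
\begin{align}\label{eq:norm}
\|F\|_2=\sigma_N\|\Phi\|_{L^2}+O(N^{-c}).
\end{align}
Take $F=h_N(1,\mu)$, where $\mu$ is Lebesgue measure on the unit ball, and let $N\le N'\le2N$. We can repeat Step 1 for the same $F$, using the periodic approximation with parameter $N'$. This gives \eqref{eq:norm} with $\sigma_{N'}$ in place of $\sigma_N$. By \eqref{eq:GK} the two values of $\|\Phi\|_{L^2}$ differ by $O(N^{-1})$, and they tend to $\sqrt v>0$. Hence $|\sigma_N-\sigma_{N'}|\le CN^{-c}$. Summing over dyadic scales, we find $\sigma\in[\int\varphi,\infty)$ such that
\begin{align}\label{eq:sigma}
\sigma_N=\sigma+O(N^{-c}).
\end{align}

\noindent\textbf{Step 3: The Gaussian limit.} The variable $F'$ is the final value of a continuous martingale with total quadratic variation
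\[
Q=\int_{-N}^0Q_r\,dr,\qquad Q_r=\int_\T\Phi(r,y)^2m_N(r,y)^2\,dy .
\]
We have $\E Q=\sigma_N^2\|\Phi\|_{L^2}^2\to\sigma^2v$ and $\|Q_r\|_p\le CN^\varepsilon\|\Phi(r,\cdot)\|^2_{L^2(\T)}$. The variables $Q_r$ and $Q_{r'}$ are independent when $|r-r'|>M$. Thus \eqref{eq:spread} gives $\Var Q\le CN^{-c}$, and $Q\to\sigma^2v$ in probability. By the Dambis--Dubins--Schwarz theorem, $F'$ converges in law to a centered Gaussian variable with variance $\sigma^2v$. By \eqref{eq:mart}, so does $F$.

Finally, $F-F'$ and $Q-\E Q$ are both $\prec1$ and both $O(N^{-c})$ in $L^2$. By interpolation they tend to zero in every $L^p$. The BDG inequality then bounds all moments of $F$ uniformly in $N$, so the moments converge.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
The variable $h(t,x)$ has the law of $U^t(0,0)$. For an interval $I=[a,b]$, write $\Delta_IV=\E[V\mid\mF_a]-\E[V\mid\mF_b]$. We split $[0,t]$ into $[0,\theta_0]$, where $\theta_0$ is a large constant, and the intervals $I=[\theta,\min(2\theta,t)]$ with $\theta=2^j\theta_0<t$. The variables $\Delta_IU^t(0,0)$ are orthogonal and add up to $U^t(0,0)-\E U^t(0,0)$. The first interval contributes $O(1)$ by Lemma \ref{lem:basic}(ii).

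For any other interval, let $N=T=\min(t,(2\theta)^{12})$. Theorem \ref{thm:pull}(ii) and Lemma \ref{lem:approx} give
\[
\|\Delta_IU^t(0,0)-\Delta_Iu^T(0,0)\|_2\le C\theta^{-1}.
\]
We have $\theta\le N\le(2\theta)^{12}$, and $\tau^2\le\theta$ because $24\kappa<1$. If $I$ meets $[T-M,T]$, then $N\le C\theta$, so the intersection has length at most $C\theta^{1/2}$. We apply \eqref{eq:CO} and both parts of Lemma \ref{lem:fact} to the point mass at the origin. Together with \eqref{eq:GK}, \eqref{eq:sigma}, and $\|K_r\|_{L^2}^2=K_2(0)r^{-d/\alpha}$, this yields
\[
\|\Delta_IU^t(0,0)\|_2=\sigma\Big(K_2(0)\int_I(1+r)^{-d/\alpha}\,dr\Big)^{1/2}+O\big(\theta^{\frac12(1-\frac d\alpha)-c}+\theta^{-1}\big).
\]
Squaring and summing gives the three statements about the variance. In (ii) we use that $K_2(0)=1/(2\pi)$.

If $d>\alpha$, the same estimate shows that $\|\E[U^t(0,0)\mid\mF_\theta]-\E U^t(0,0)\|_2\le C\theta^{-c}$, uniformly in $t$. For fixed $\theta$, the variable $U^t(0,0)-\E[U^t(0,0)\mid\mF_\theta]$ converges in $L^2$ as $t\to\infty$, by Theorem \ref{thm:pull}(ii). This proves the last claim.
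\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:fact}]
The last statement follows from Minkowski's inequality, Lemma \ref{lem:dens}, and $m_N\prec1$. We turn to \eqref{eq:fact}. We may split $I$ into intervals of length between $\frac12$ and $1$, on each of which $G_{1+r-s}$ varies by a bounded factor. By Minkowski's inequality it then suffices to show that for $|I|\le1$ and all $x,y$,
\begin{align}\label{eq:ratio}
\int_I\E\Big|\frac{\bar k^T(s,x;r,y)}{G_{1+r-s}(x-y)}-m_N(r,y)\Big|^2dr\le CN^{-c}.
\end{align}
Fix $r\in I$, $y\in\T$, and $s'\in[r-\tau-1,r-\tau]$. Let $w(r',z)=k^T(r',z;r,y)$ for $r'\le r$. Then $0\le w\le\|\varphi\|_\infty$, and $w(r',X_{r'})$ is a martingale.
\smallskip

\noindent\textbf{Step 1: The drift before time $s'$ can be discarded.} We work on $\mG^T_\varepsilon$. Let $\vartheta=N^{-\varepsilon}\tau$, and take $\varepsilon$ so small that $\eta=N^{2\varepsilon}\vartheta^{-\delta}\le1$. Since $w\ge0$, \eqref{eq:K} gives $|\nabla P_\vartheta w|\le C\vartheta^{-1/\alpha}P_\vartheta w$. The two bounds of Lemma \ref{lem:duh} on $[s',s'+\tau]$ therefore show that, for all $z$,
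\begin{align}\label{eq:harnack}
w(s',z)=e^{O(\eta)}P_\vartheta\hat w(z)+O(n^{-d-3}),\qquad\hat w(z)=\int w(r',z+z')\,\pi(dr',dz')\ge0 .
\end{align}
We now use the martingale property, \eqref{eq:harnack}, Lemma \ref{lem:dens}(i), and \eqref{eq:harnack} again:
\begin{align*}
w(s,x)=\bE_{s,x}w(s',X_{s'})&=e^{O(\eta)}\int_\T\hat w(z)\,\bE_{s,x}G_\vartheta(X_{s'}-z)\,dz+O(n^{-d-3})\\
&=e^{O(\eta)}P_{s'-s}P_\vartheta\hat w(x)+O(n^{-d-3})\\
&=e^{O(\eta)}(P_{s'-s}w)(s',x)+O(n^{-d-3}).
\end{align*}
By Lemma \ref{lem:dens}(ii), $(P_{s'-s}w)(s',x)\le N^{C\varepsilon}G_{1+r-s}(x-y)$. Since $\varepsilon$ can be taken arbitrarily small, \eqref{eq:G} and Remark \ref{rem:prec}(b) give
\begin{align}\label{eq:step1}
w(s,x)-\int_\T G_{s'-s}(x-z)\,w(s',z)\,dz\prec\tau^{-\delta}G_{1+r-s}(x-y).
\end{align}

\noindent\textbf{Step 2: Freezing the kernel.} We claim that
\begin{align}\label{eq:freeze}
\int_\T G_\tau(z-y)\,\big|G_{s'-s}(x-z)-G_{1+r-s}(x-y)\big|\,dz\le C\tau^{-1/3}G_{1+r-s}(x-y).
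\end{align}
Recall that $r-s\ge\tau^2$. If $z$ is within distance $\tau^{3/(2\alpha)}$ of $y$ in $\T$, then by \eqref{eq:G} the ratio of the two kernels inside the absolute value is $1+O(\tau^{-1/(2\alpha)}+\tau^{-1})$. For the other $z$, \eqref{eq:K} gives $G_\tau(z-y)\le C\tau^{-1/2}G_{\tau^{3/2}}(z-y)$. Their contribution is thus at most $C\tau^{-1/2}(G_{s'-s+\tau^{3/2}}+G_{1+r-s})(x-y)$, and these two kernels are comparable. This proves \eqref{eq:freeze}.

By Lemma \ref{lem:dens}, $w(s',z)\prec G_\tau(z-y)$. We combine this with \eqref{eq:step1} and \eqref{eq:freeze}, average over $s'$, and condition on $\mF_r$. The result is
\begin{align}\label{eq:step2}
\frac{\bar k^T(s,x;r,y)}{G_{1+r-s}(x-y)}-m^T(r,y)\prec\tau^{-\delta}+\tau^{-1/3},\qquad m^T(r,y)=\int_{r-\tau-1}^{r-\tau}\int_\T\bar k^T(s',z;r,y)\,dz\,ds' .
\end{align}

\noindent\textbf{Step 3: Changing the terminal time.} For $s'$ as above we have $s'+M\le T$. By stationarity in space,
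\[
\int_{s'+\tau}^{s'+\tau+1}\E\big|(\bar k^T-\bar k^{s'+M})(s',z;r,y)\big|^2\,dr=a_{s'}(z-y)^2
\]
for some function $a_{s'}\ge0$ on $\T$. Lemma \ref{lem:dens} gives $a_{s'}\le CN^\varepsilon G_\tau$. On the other hand, \eqref{eq:CO}, It\^o's isometry, and Lemma \ref{lem:forget} with $t=s'+\tau+1$ give
\[
\|a_{s'}\|_{L^2(\T)}\le CN^\varepsilon\tau M^{-1/6}=CN^\varepsilon\tau^{-1-d/\alpha}.
\]
We use the $L^2$ bound on $B(0,\tau^{2/\alpha})$ and the pointwise bound outside this ball. This yields $\|a_{s'}\|_{L^1(\T)}\le CN^\varepsilon\tau^{-1}$. As $r$ ranges over $I$, the time $s'$ ranges over an interval of length at most two. By the inequalities of Jensen and Minkowski,
\[
\int_I\E|m^T(r,y)-m_N(r,y)|^2\,dr\le2\sup_{s'}\|a_{s'}\|_{L^1(\T)}^2\le CN^{2\varepsilon}\tau^{-2}.
\]
Together with \eqref{eq:step2} and $\tau=N^\kappa$, this proves \eqref{eq:ratio}.
\end{proof}

\section{Extensions and remarks}\label{sec:rem}

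\subsection{Tilted initial data}
By the shear invariance used in Lemma \ref{lem:shear}, the solution with initial data $q\cdot x$ has the law of $q\cdot x+\frac12|q|^2t+h(t,x+qt)$. All our results therefore hold for planar initial data, in the frame moving with velocity $-q$. We have not treated more general initial data. In particular, Theorem \ref{thm:pull} does not assert uniqueness of stationary solutions.

\subsection{The range $\alpha\ge3/2$}
Apart from Theorem \ref{thm:rough}, our theorems do not cover this range. The obstruction lies in the proof of Theorem \ref{thm:wander}: the bootstrap stops at the KPZ values $\beta=1/3$ and $\zeta=2/3$, and we need $\zeta<1/\alpha$. For $d=1$ the restriction is expected to be necessary, since a KPZ phase is predicted for $\alpha>3/2$ \cite{Ka}. We do not prove that this phase exists. For $d\ge2$ the KPZ dynamic exponent is believed to exceed $3/2$, and Theorem \ref{thm:EW} may well hold up to that exponent. Reaching it by our method would require a roughness bound better than $1/2$.

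\appendix

\section{Two auxiliary proofs}\label{sec:app}

We first prove the approximation result from Section \ref{sec:setup}.

\begin{proof}[Proof of Lemma \ref{lem:approx}]
We omit $T$. The kernel of the Wiener integral $\Psi(s,x)$ is $\bE\varphi(x+Z_{s,r}+\sqrt{2\nu}B_{s,r}-y)$. The kernel of $\Psi_n(s,x)$ is obtained by replacing $\nu$ by $\nu_n$, periodizing $\varphi$, and restricting $y$ to $\T$. If $|x|\le n/2$, the last two operations have no effect outside an event of $\bP$-probability at most $CNn^{-\alpha}$. Also $|\sqrt{2\nu_n}-\sqrt{2\nu}|\le(2/n)^{1/2}$. Hence, for every $j\ge0$ and all $x\in\R^d$,
\[
\|\nabla^j\Psi(s,x)\|_p+\|\nabla^j\Psi_n(s,x)\|_p\le CN^{1/2},\qquad\|\nabla^j(\Psi_n-\Psi)(s,x)\|_p\le CN^{3/2}\big(\langle x\rangle/n\big)^{\alpha/16}.
\]
For $|x|>n/2$ the second bound follows from the first. Let
\[
[f]^2=\int_s^T\sup_z\,\langle z\rangle^{-\alpha/4}|f(r,z)|^2\,dr,\qquad\Xi=1+[\nabla\Psi]+[\nabla\Psi_n]+[\nabla^2\Psi].
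\]
We apply the Sobolev embedding on unit cubes and sum the $p$-th powers, with $p>16d/\alpha$. This gives
\[
\|\Xi\|_p\le CN^2,\qquad\big\|[\nabla(\Psi_n-\Psi)]\big\|_p\le CN^2n^{-\alpha/16}.
\]

Now let $|x|\le N^{d_0}$, and let $a$ be a control with $|a|_2^2=\bE\int_s^T|a_r|^2dr$. Let $\tilde X$ be any convex combination of the two controlled paths with viscosities $\nu$ and $\nu_n$. Below, the exponents $C'$ depend only on $d$ and $\alpha$. We have $\bE\langle\tilde X_r\rangle^{\alpha/2}\le CN^{C'}(1+|a|_2)^{\alpha/2}$. Two applications of the Cauchy--Schwarz inequality give
\[
\bE\int_s^T|a_r|\,|f(r,\tilde X_r)|\,\langle B_{s,r}\rangle\,dr\le CN^{C'}[f]\,(1+|a|_2)^{5/4}.
\]
The control $a=0$ has payoff zero. Therefore both suprema are finite and can be restricted to $|a|_2\le CN^{C'}\Xi^{4/3}$. For such controls, the two payoffs differ by at most
\[
CN^{C'}\big([\nabla(\Psi_n-\Psi)]+n^{-1/2}[\nabla^2\Psi]\big)\,\Xi^{5/3}.
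\]
H\"older's inequality completes the proof.
\end{proof}

The next lemma is the classical formula for the generator of a second quantized group. We include the proof because we need it under a weak domain assumption. Let $I_j$ denote the multiple Wiener integrals over a real separable Hilbert space $\mathcal H$, see \cite{Nu}.

\begin{lem}\label{lem:ibp}
Let $(O_\theta)_{\theta\in\R}$ be a strongly continuous group of orthogonal maps of $\mathcal H$ with generator $\mathcal A$. Let $F=\sum_jI_j(f_j)$ and $\Gamma=\sum_jI_j(g_j)$ belong to $\mathbb D^{1,2}$. Assume that $DF$ lies in the domain of $\mathcal A$ almost surely and that $\E\|\mathcal ADF\|_{\mathcal H}^2<\infty$. Then $F_\theta=\sum_jI_j(O_\theta^{\otimes j}f_j)$ satisfies
\[
\frac d{d\theta}\Big|_{\theta=0}\E[F_\theta\Gamma]=\E\langle\mathcal ADF,D\Gamma\rangle_{\mathcal H}.
\]
\end{lem}

\begin{proof}
Let $\mathcal A_1$ denote $\mathcal A$ acting on the first variable. Since $\mathcal A$ is closed and commutes with the chaos projections, each $f_j$ lies in the domain of $\mathcal A_1$, and
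\[
\sum_jj\,j!\,\|\mathcal A_1f_j\|^2=\E\|\mathcal ADF\|_{\mathcal H}^2<\infty,\qquad\sum_jj\,j!\,\|g_j\|^2=\E\|D\Gamma\|_{\mathcal H}^2<\infty .
\]
The kernels are symmetric. Termwise differentiation of $\E[F_\theta\Gamma]=\sum_jj!\langle O_\theta^{\otimes j}f_j,g_j\rangle$ therefore gives the series $\sum_jj\,j!\langle O_\theta^{\otimes j}\mathcal A_1f_j,g_j\rangle$. It converges uniformly in $\theta$ by the Cauchy--Schwarz inequality, and at $\theta=0$ it equals $\E\langle\mathcal ADF,D\Gamma\rangle_{\mathcal H}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCK} Y.~Bakhtin, E.~Cator, and K.~Khanin. Space-time stationary solutions for the Burgers equation. \emph{J. Amer. Math. Soc.}, 27:193--238, 2014.

\bibitem{BK} Y.~Bakhtin and K.~Khanin. On global solutions of the random Hamilton--Jacobi equations and the KPZ problem. \emph{Nonlinearity}, 31:R93--R121, 2018.

\bibitem{BL} R.~F. Bass and D.~A. Levin. Harnack inequalities for jump processes. \emph{Potential Anal.}, 17:375--388, 2002.

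\bibitem{BGS} C.~Bernardin, P.~Gon\c calves, and S.~Sethuraman. Occupation times of long-range exclusion and connections to KPZ class exponents. \emph{Probab. Theory Related Fields}, 166:365--428, 2016.

\bibitem{BG} R.~M. Blumenthal and R.~K. Getoor. Some theorems on stable processes. \emph{Trans. Amer. Math. Soc.}, 95:263--273, 1960.

\bibitem{BJ} K.~Bogdan and T.~Jakubowski. Estimates of heat kernel of fractional Laplacian perturbed by gradient operators. \emph{Comm. Math. Phys.}, 271:179--198, 2007.

\bibitem{CCGO} G.~Cannizzaro, P.~Cardoso, L.~Gr\"afner, and A.~Occelli. Equilibrium fluctuations for a multi-species particle system with long jumps. arXiv:2604.03777, 2026.

\bibitem{CSZ} F.~Caravenna, R.~Sun, and N.~Zygouras. The two-dimensional KPZ equation in the entire subcritical regime. \emph{Ann. Probab.}, 48:1086--1127, 2020.

\bibitem{DF} A.~Debussche and N.~Fournier. Existence of densities for stable-like driven SDE's with H\"older continuous coefficients. \emph{J. Funct. Anal.}, 264:1757--1778, 2013.

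\bibitem{Du} A.~Dunlap. Existence of stationary stochastic Burgers evolutions on $\mathbf R^2$ and $\mathbf R^3$. arXiv:1910.12305, 2019.

\bibitem{DGRZ} A.~Dunlap, Y.~Gu, L.~Ryzhik, and O.~Zeitouni. Fluctuations of the solutions to the KPZ equation in dimensions three and higher. \emph{Probab. Theory Related Fields}, 176:1217--1258, 2020.

\bibitem{ES} O.~Enchev and D.~W. Stroock. Rademacher's theorem for Wiener functionals. \emph{Ann. Probab.}, 21:25--33, 1993.

\bibitem{GJ} P.~Gon\c calves and M.~Jara. Density fluctuations for exclusion processes with long jumps. \emph{Probab. Theory Related Fields}, 170:311--362, 2018.

\bibitem{GQ} Y.~Gu and J.~Quastel. Integration by parts and invariant measure for KPZ. \emph{Comm. Math. Phys.}, 406, 2025.

\bibitem{Im} C.~Imbert. A non-local regularization of first order Hamilton--Jacobi equations. \emph{J. Differential Equations}, 211:218--246, 2005.

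\bibitem{JLR} E.~R. Jakobsen, R.~\O. Lien, and A.~Rutkowski. A Schauder regularity theory for nonlocal and mixed local-nonlocal viscous Hamilton--Jacobi equations. arXiv:2512.07999, 2025.

\bibitem{JZ} W.~Jing and Q.~Zhang. Stochastic homogenization of non-local Hamilton--Jacobi--Bellman equations. arXiv:2608.06814, 2026.

\bibitem{KW} G.~Karch and W.~A. Woyczy\'nski. Fractal Hamilton--Jacobi--KPZ equations. \emph{Trans. Amer. Math. Soc.}, 360:2423--2442, 2008.

\bibitem{KPZ} M.~Kardar, G.~Parisi, and Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.}, 56:889--892, 1986.

\bibitem{Ka} E.~Katzav. Growing surfaces with anomalous diffusion: results for the fractal Kardar--Parisi--Zhang equation. \emph{Phys. Rev. E}, 68:031607, 2003. arXiv:cond-mat/0303178.

\bibitem{Le} K.~L\^e. A stochastic sewing lemma and applications. \emph{Electron. J. Probab.}, 25, paper 38, 2020.

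\bibitem{LZ} D.~Lygkonis and N.~Zygouras. Edwards--Wilkinson fluctuations for the directed polymer in the full $L^2$-regime for dimensions $d\ge3$. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 58:65--104, 2022.

\bibitem{MU} J.~Magnen and J.~Unterberger. The scaling limit of the KPZ equation in space dimension 3 and higher. \emph{J. Stat. Phys.}, 171:543--598, 2018.

\bibitem{MW} J.~A. Mann, Jr. and W.~A. Woyczy\'nski. Growing fractal interfaces in the presence of self-similar hopping surface diffusion. \emph{Physica A}, 291:159--183, 2001.

\bibitem{NP} C.~M. Newman and M.~S.~T. Piza. Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.}, 23:977--1005, 1995.

\bibitem{NCC} M.~Nicoli, R.~Cuerno, and M.~Castro. Dynamical renormalization group study for a class of non-local interface equations. arXiv:1110.0431, 2011.

\bibitem{Nu} D.~Nualart. \emph{The Malliavin Calculus and Related Topics}. Springer, second edition, 2006.

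\bibitem{SW} R.~L. Schilling and J.~Wang. On the coupling property of L\'evy processes. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 47:1147--1159, 2011.

\bibitem{Se} S.~Sethuraman. On microscopic derivation of a fractional stochastic Burgers equation. \emph{Comm. Math. Phys.}, 341:625--665, 2016.

\end{thebibliography}

\end{document}
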